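\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Homeo}{\mathrm{Homeo}_+}
\newcommand{\Diff}{\mathrm{Diff}_+}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\girth}{\mathrm{girth}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{center} {\bf {\LARGE Girth Alternative and Laws for Groups of Diffeomorphisms of the Interval}} \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}

\begin{center} {\small ABSTRACT: We prove the Girth Alternative for groups of interval homeomorphisms whose log-derivatives have bounded variation. This covers $C^2$ diffeomorphisms as well as piecewise linear and piecewise projective maps, and one extra generator always suffices. We also determine the laws of all such groups. In contrast, we construct a 2-generated group of $C^1$ diffeomorphisms of the interval which satisfies a law and is not virtually solvable; its derivatives can have any prescribed modulus of continuity weaker than all H\"older moduli.} \end{center}

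\vspace{1cm}

\section{Introduction}

The girth of a finitely generated group, introduced by Schleimer [S], measures how closely its Cayley graphs can imitate a tree.

\begin{defn}
The {\em girth} of a $k$-tuple of elements of a group $\Gamma$ is the least length of a nontrivial reduced word of the free group $\F_k$ which vanishes on it. We write $\girth_k(\Gamma)$ for the supremum of the girths of all generating $k$-tuples, and put $\girth(\Gamma)=\sup_k\girth_k(\Gamma)$. The least number of generators of $\Gamma$ is denoted by $d(\Gamma)$.
\end{defn}

A non-cyclic group with a (nontrivial) law has finite girth, since such a group has a law in two variables. A class of groups satisfies the {\em Girth Alternative} if each of its finitely generated members is virtually solvable or has infinite girth. This is known, for instance, for linear, hyperbolic and one-relator groups [Ak2], convergence groups [Y], and subgroups of mapping class groups [N].

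\medskip

Let $I=[0,1]$. Akhmedov [Ak3] proved the alternative for the piecewise linear group $PL_o(I)$: a finitely generated non-solvable subgroup has $\girth_{2d(\Gamma)}(\Gamma)=\infty$. He asked whether it holds for $\Homeo(I)$ and for $\Diff(I)$; the case of $\Diff^2(I)$ is singled out as open in [Ak5]. He later settled the case of groups of diffeomorphisms whose nontrivial elements have finitely many fixed points, which includes the analytic case [Ak4]. Akhmedov and Mishra [AM] have announced that the alternative fails for $\Homeo(I)$, referring to a paper in preparation which we have not seen.

On the side of laws, Navas [Na1] proved that a group of analytic diffeomorphisms of $I$ with a law is solvable. He asked whether every subgroup of $\Homeo(\R)$ with a law is virtually solvable (Question (i) there). He expected a negative answer, expected his theorem to persist in class $C^{1+\alpha}$, and left the $C^1$ case undecided.

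\medskip

Let $\PP(I)$ be the group of all $f\in\Homeo(I)$ of the form $f(x)=\int_0^x e^{\varphi}$ with $\varphi$ of bounded variation. It contains $PL_o(I)$, the groups $\Diff^2(I)\subset\Diff^{1+bv}(I)$, and the piecewise projective groups of [Mo]. Our main result is the following.

\begin{thm}\label{main}
If $\Gamma\le\PP(I)$ is finitely generated and not solvable, then $\girth_k(\Gamma)=\infty$ for every $k\ge d(\Gamma)+1$. More precisely, if $s_1,\dots,s_d$ generate $\Gamma$, then $(s_1,\dots,s_d,1)$ is Nielsen equivalent to tuples of arbitrarily large girth.
\end{thm}

Along the way we find all laws of all subgroups of $\PP(I)$. Below, $G^{(r)}$ is the $r$-th derived subgroup of $G$, and $\F$ is a free group of any rank.

\begin{thm}\label{laws}
If $\Gamma\le\PP(I)$ satisfies a law $w\in\F\setminus\F^{(r+1)}$, then $\Gamma^{(r)}=1$. Hence a non-solvable subgroup of $\PP(I)$ has no law, and the laws of a subgroup of derived length $r$ are exactly the elements of $\F^{(r)}$.
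\end{thm}

The case $r=1$ contains the theorem of Plante and Thurston [PT] that nilpotent subgroups of $\Diff^2(I)$ are abelian.

\begin{cor}
For a finitely generated non-cyclic subgroup of $\PP(I)$ the following are equivalent: it has finite girth; it has a law; it is virtually solvable; it is solvable.
\end{cor}

None of this survives in class $C^1$. For a concave modulus of continuity $\omega$, let $\Diff^{1,\omega}(I)$ be the group of $C^1$ diffeomorphisms whose derivative has a multiple of $\omega$ as a modulus of continuity.

\begin{thm}\label{counter}
Suppose that $\omega(s)/s^{\alpha}\to\infty$ as $s\to0$, for every $\alpha>0$. Then $\Diff^{1,\omega}(I)$ has a 2-generated subgroup, without global fixed points in $(0,1)$, which satisfies the law $\big[[x_1,x_2]^4,[x_3,x_4]^4\big]=1$ and is not virtually solvable. In particular, the Girth Alternative fails for $\Diff^1(I)$ and for $\Homeo(I)$.
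\end{thm}

Thus Akhmedov's question has a negative answer in classes $C^0$ and $C^1$, and a positive one from class $C^{1+bv}$ on. Navas's question has a negative answer, already in class $C^1$. We have not been able to decide the following two questions.

\medskip

{\bf Question 1.} Does the Girth Alternative hold for $\Diff^{1+\alpha}(I)$, $0<\alpha<1$?

\medskip

{\bf Question 2.} Does Theorem \ref{main} hold for $k=d(\Gamma)$? Brin [Br] proved this for Thompson's group $F$.

\bigskip

\section{Germs at an Endpoint: Review of the Arguments of Thurston and Kopell}

Maps are composed from right to left, and $\Homeo(I)$ carries the uniform topology. An {\em orbital} of a group, or of an element, is a component of the complement of its fixed set. A group is {\em irreducible} if $(0,1)$ is an orbital; every orbit in $(0,1)$ then accumulates at both $0$ and $1$.

Two $k$-tuples are {\em Nielsen equivalent} if they differ by an automorphism of $\F_k$. Let $S=(s_1,\dots,s_d)$ generate $\Gamma$; we always take $d\ge2$, allowing repetitions. We write $\NN(S)$ for the Nielsen class of $(s_1,\dots,s_d,1)$. It contains $(S',g)$ for every $g\in\Gamma$ and every $S'$ Nielsen equivalent to $S$. Note that the conjugates of $S$ by elements of $\Gamma$ are Nielsen equivalent to $S$. An {\em identity} of $\NN(S)$ is a nontrivial word $w\in\F_{d+1}'$ which vanishes on every tuple of $\NN(S)$.

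\begin{lem}\label{ident}
If the girth is bounded on $\NN(S)$, then $\NN(S)$ has an identity.
\end{lem}

\begin{proof}
Every tuple kills one of finitely many nontrivial words. Intersect $\F_{d+1}'$ with the normal closures of these words. Finitely many nontrivial normal subgroups of a non-abelian free group have nontrivial intersection.
\end{proof}

For $f\in\PP(I)$ let $Df$ be the right derivative, $Df(1)$ its limit at $1$, and $V(f)$ the total variation of $\log Df$. Suppose that $t\in\PP(I)$ has the orbital $(p,1)$, with $t(x)>x$ there. The images of $[x,t(x)]$ under the powers of $t$ have disjoint interiors, so the chain rule gives
\begin{equation}\label{dist}
|\log Dt^n(y)-\log Dt^n(z)|\le V(t)\qquad(y,z\in[x,t(x)],\ x\in(p,1),\ n\in\Z).
\end{equation}

For the rest of this section $\Gamma=\langle S\rangle\le\PP(I)$ is irreducible. We first recall the argument of Thurston [T]. In the coordinate $y=-\log(1-x)$, an element $f$ reads $y\mapsto y+\Delta_f(y)$, where $\Delta_f$ is bounded and its derivative tends to $0$ as $y\to\infty$. Therefore
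$$\Delta_{fg}(y)=\Delta_f(y)+\Delta_g(y)+o(|\Delta_g(y)|).$$
Put $\delta=\max_i|\Delta_{s_i}|>0$. By induction on word length, $\Delta_f=O(\delta)$ for all $f\in\Gamma$. Hence every sequence $y_n\to\infty$ has a subsequence along which $\Delta_f(y_n)/\delta(y_n)$ converges for all $f$. The limit is a homomorphism $\tau:\Gamma\to\R$ with $\max_i|\tau(s_i)|=1$. We call it a {\em limit character at $1$}.

If there is only one, we denote it by $\tau_1$; then $\Delta_f/\delta\to\tau_1(f)$. We define $\tau_0$ symmetrically, choosing the sign so that, for $j=0,1$, the inequality $\tau_j(f)>0$ implies $f(x)>x$ near $j$.

The next lemma is a version of Kopell's lemma [K]. Like the one after it, it has a mirror image at $0$.

\begin{lem}\label{kopell}
Assume that $\tau_1$ exists and $\tau_1(t)>0$. Let $p$ be the largest fixed point of $t$ in $[0,1)$, and write $f_n=t^{-n}ft^n$. There is a constant $C$ such that, whenever $|\tau_1(f)|<\tau_1(t)$ and $K\subset(p,1)$ is compact,
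\begin{enumerate}
\item[(a)] $t^{-1}\le f_n\le t$ on $K$ for large $n$;
\item[(b)] $\limsup_{n\to+\infty}\sup_K|f_n(x)-x|\le C|\tau_1(f)|$;
\item[(c)] $\limsup_{n\to+\infty}\sup_K|\log Df_n|\le V(t)+|\log Df(1)|$.
\end{enumerate}
In particular, if $f\in\Gamma'$, then $f_n\to\id$ on $K$ and the bound in (c) is $V(t)$.
\end{lem}

\begin{proof}
For $x\in K$, the point $z=t^n(x)$ tends uniformly to $1$. Since $\Delta_f/\Delta_t\to\tau_1(f)/\tau_1(t)$ and $\Delta_{t^{-1}}/\Delta_t\to-1$, we eventually have $f(z)\in[t^{-1}z,tz]$. This is (a). The logarithmic coordinate has bounded distortion on the intervals $[t^{-1}z,tz]$. By (\ref{dist}),
$$\frac{|f_n(x)-x|}{tx-t^{-1}x}\le e^{2V(t)}\frac{|f(z)-z|}{tz-t^{-1}z}\le C|\tau_1(f)|+o(1),$$
which gives (b). Finally,
$$\log Df_n(x)=\log Df(z)+\log Dt^n(x)-\log Dt^n(f_nx),$$
so (c) follows from (a) and (\ref{dist}).
\end{proof}

\begin{lem}\label{euclid}
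In the setting of Lemma \ref{kopell}, suppose that either $\tau_1(t)$ generates $\tau_1(\Gamma)$, or $\tau_1(\Gamma)$ is not cyclic. Then $(t,\id,\dots,\id)$ is a limit, locally uniformly on $(p,1)$, of tuples Nielsen equivalent to $S$.
\end{lem}

\begin{proof}
Run the Euclidean algorithm on the numbers $\tau_1(s_i)$ by Nielsen moves. In the cyclic case we reach $(\tau_1(t),0,\dots,0)$. In the non-cyclic case we can make $\tau_1(s_2)$ nonzero and arbitrarily small. Multiplying the other entries by powers of $s_2$, we then come arbitrarily close to $(\tau_1(t),0,\dots,0)$. Now conjugate the tuple by $t^n$, and apply Lemma \ref{kopell}(b) to $t^{-1}s_1,s_2,\dots,s_d$.
\end{proof}

\bigskip

\section{Girth of Subgroups with Oscillating Generators}

The following criterion needs no regularity. Its last step is the finite ping-pong of [Ak3], [Ak4] and [Na1], with the generating tuples of [Ak4].

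\begin{prop}\label{osc}
Let $\Gamma=\langle S\rangle\le\Homeo(I)$ be irreducible. Suppose that there are points $c_1<c_2<\cdots$ in $(0,1)$ with $(-1)^j(s_i(c_j)-c_j)>0$ for all $i,j$. Then the girth is unbounded on $\NN(S)$.
\end{prop}

\begin{proof}
The elements $g\in\Gamma$ with $(-1)^j(g(c_j)-c_j)>0$ for all $j$ form a semigroup $\Sigma$. Each of them has a fixed point in every $(c_j,c_{j+1})$. Hence
\begin{equation}\label{marker}
g^n[c_i,c_j]\subset[c_{i-1},c_{j+1}]\qquad(g\in\Sigma,\ n\in\Z,\ 2\le i\le j).
\end{equation}
Fix $m\ge1$ and put $Z=[c_2,c_{4m+4}]$.

\medskip

{\em Step 1. There is a finite set $A\subset Z$ such that every neighborhood of $A$ contains $\Fix(\gamma)\cap Z$ for some $\gamma\in\Sigma$.}

Let $e_i(x)=\lim_{n\to+\infty}s_i^n(x)$ and $e=e_d\circ\dots\circ e_1$. The non-decreasing map $e$ is approximated on any finite set by elements $s_d^{n_d}\cdots s_1^{n_1}\in\Sigma$: choose $n_d$ first, then $n_{d-1}$, and so on.

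For any $X\subset I$, an accumulation point $y$ of $e_i(X)$ is fixed by $s_i$ and is an accumulation point of $X$. Indeed, suppose that the points $e_i(x_n)$ are distinct and tend to $y$. Then those $x_n$ which are not fixed by $s_i$ lie in distinct orbitals of $s_i$, whose lengths tend to $0$; so $x_n\to y$. It follows that the accumulation points of $e(I)$ are fixed by all of $\Gamma$. By (\ref{marker}), $e$ therefore takes finitely many values on $Z$.

Let $A$ consist of the endpoints of $Z$, the points of $e(Z)\cap Z$, and the discontinuities of $e|_Z$. Every $y\in Z\setminus A$ has a closed neighborhood $J$ on which $e$ is constant, with value outside $J$. An element close to $e$ at the endpoints of $J$ has no fixed point in $J$. Compactness completes the step.

\medskip

{\em Step 2. Replacing $S$ by a Nielsen equivalent tuple in $\Sigma$, we may assume that $s_i(A)\cap A=\emptyset$ for all $i$.}

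If $h$ moves $a$, then the points $gh^L(a)$ are distinct, so they avoid $A$ for large $L$. If $h$ fixes $a$, they all equal $g(a)$. For $i=2,\dots,d$ in turn, replace $s_1$ by $s_1s_i^L$ with $L$ large. By irreducibility, the new $s_1$ moves every point of $A$. Now replace $s_i$ by $s_is_1^L$ for $i\ge2$, and then $s_1$ by $s_1s_2^L$, each time with $L$ large.

\medskip

{\em Step 3.} By Steps 1 and 2, there is $\gamma\in\Sigma$ such that the maps $s_i^{\pm1}$ send $\Fix(\gamma)\cap Z$ off itself. Put $\beta=\gamma^L$ and $r=m+1$, and consider
$$(\beta^{r}s_1\beta^{r},\ \beta^{2r}s_2\beta^{2r},\ \dots,\ \beta^{dr}s_d\beta^{dr},\ \beta)\in\NN(S).$$
A nontrivial reduced word of length at most $m$ in this tuple has the form $W=\beta^{n_q}h_q\cdots\beta^{n_1}h_1\beta^{n_0}$. Here $0\le q\le m$, each $h_j$ is some $s_i^{\pm1}$, and the $n_j$ are nonzero and independent of $L$.

Follow the point $y=c_{2m+3}$, which $\gamma$ does not fix. By (\ref{marker}) it stays in $Z$. As $L\to\infty$, the point $\beta^{n_0}(y)$ tends to a fixed point of $\gamma$. The map $h_1$ sends this fixed point into an orbital of $\gamma$. So $\beta^{n_1}h_1\beta^{n_0}(y)$ again tends to a fixed point of $\gamma$, and so on. Thus $W(y)\ne y$ for large $L$. There are finitely many words to consider, so for large $L$ the girth exceeds $m$.
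\end{proof}

\begin{cor}\label{unique}
If $\Gamma=\langle S\rangle\le\PP(I)$ is irreducible and $\NN(S)$ has an identity, then $\tau_0$ and $\tau_1$ exist.
\end{cor}

\begin{proof}
Let $\tau\ne\tau'$ be limit characters at $1$, viewed through $S$ as linear forms on $\R^d$. By their normalization, neither is a positive multiple of the other. So the open cone $\{\tau>0>\tau'\}$ is nonempty. It contains a basis of $\Z^d$: complete a primitive vector $v$ of the cone to a basis, and add large multiples of $v$ to the other vectors. Since $\mathrm{Aut}(\F_d)$ maps onto $GL_d(\Z)$, we may assume that $\tau(s_i)>0>\tau'(s_i)$ for all $i$. Choosing the $c_j$ alternately from the sequences defining $\tau'$ and $\tau$, we contradict Proposition \ref{osc}. The other endpoint is symmetric.
\end{proof}

\bigskip

\section{Proofs of Theorems \ref{main} and \ref{laws}}

Let $w\in\F_k'$ be a nontrivial reduced word. Read from right to left, it traces a closed path from $0$ in the Cayley graph of $\Z^k$. Attach a letter $x_{v,i}$ to the edge from $v$ to $v+e_i$, where $e_1,\dots,e_k$ is the standard basis. Let $w^\sharp$ be the word in these letters which records the path. For any group elements $\theta,b_1,\dots,b_k$ and any $E\in\Z^k$, telescoping gives
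\begin{equation}\label{edge}
w(\theta^{E_1}b_1,\dots,\theta^{E_k}b_k)=w^\sharp\quad\text{evaluated at}\quad x_{v,i}=\theta^{-\langle v,E\rangle}b_i\theta^{\langle v,E\rangle}.
\end{equation}
The fundamental group of this graph is $\F_k'$. So deleting from $w^\sharp$ the letters of a maximal tree expresses $w$ in a free basis of $\F_k'$. In particular, the word $w^\flat$ obtained by deleting all letters $x_{v,2}$ is nontrivial, because these edges form a forest.

Fix an integer $L>|w|$ and put
$$E(M)=(LM+1,\ M,\ L^2M,\ \dots,\ L^{k-1}M).$$
For distinct vertices $v,v'$ of the path, $|\langle v-v',E(M)\rangle|\to\infty$ as $M\to\infty$.

\medskip

We now treat irreducible groups in two cases. The first proposition adapts the wreath product arguments of [Ak1] and [BE], with elements which become small far away in place of finitely supported ones.

\begin{prop}\label{trans}
Let $\Gamma=\langle S\rangle\le\PP(I)$ be irreducible. Assume that $\tau_0$ and $\tau_1$ exist and are both positive on some $f\in\Gamma$.
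\begin{enumerate}
\item[(a)] If $w\in\F_k'$ is a law of $\Gamma$, then $w^\sharp$ is a law of $\Gamma'$.
\item[(b)] If $w$ is an identity of $\NN(S)$, then $w^\flat$ is a law of $\Gamma'$.
\end{enumerate}
\end{prop}

\begin{proof}
We first find $t\in\Gamma$ with $\tau_0(t),\tau_1(t)>0$ and without fixed points in $(0,1)$. We have $f(x)>x$ on $(0,1)$ outside some compact interval $J$, which we take minimal; if $J$ is empty, put $t=f$. Otherwise choose $\gamma\in\Gamma$ with $\gamma(J)$ entirely to the right of $J$, and put $g=\gamma f\gamma^{-1}$. For large $n$, the map $g^n$ sends $J$ to the right of $J$, and $f^n$ sends $\gamma(J)$ to the right of $\gamma(J)$. Then $t=g^nf^n$ satisfies $t(x)>x$ on $(0,1)$.

By Lemma \ref{kopell} at both endpoints, $t^{-n}at^n\to\id$ as $|n|\to\infty$, for every $a\in\Gamma'$.

Next we find $\theta$ in the closure $\overline\Gamma\subset\Homeo(I)$ such that $t$ is a positive power of $\theta$, and $(\theta,\id,\dots,\id)$ is a limit of tuples Nielsen equivalent to $S$. If $\tau_1(\Gamma)$ is not cyclic, take $\theta=t$ and use Lemma \ref{euclid}. Otherwise we may assume that $\tau_1(s_i)=0$ for $i\ge2$. Replacing $t$ by $t^2$, we may also assume that $\tau_1(t)=q\tau_1(s_1)$ with $q\ge2$. By Lemma \ref{kopell}(a),(c) and the Arzel\`a--Ascoli theorem, a subsequence of $t^{-n}s_1t^n$ converges to a homeomorphism $\theta$. By Lemma \ref{kopell}(b), $\theta^q=t$, and $t^{-n}s_it^n\to\id$ for $i\ge2$.

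Let $B\le\overline\Gamma$ be generated by the groups $\theta^n\Gamma'\theta^{-n}$, $n\in\Z$. Then
\begin{equation}\label{decay}
\theta^{-n}b\theta^n\to\id\quad\text{as }|n|\to\infty,\quad\text{for every }b\in B.
\end{equation}
Given $a_{v,i}\in\Gamma'$, put
$$b_i=\prod_v\theta^{\langle v,E(M)\rangle}a_{v,i}\,\theta^{-\langle v,E(M)\rangle}\in B,$$
where $v$ runs over the vertices of the path in a fixed order. By (\ref{edge}) and (\ref{decay}),
\begin{equation}\label{limit}
w(\theta^{E_1(M)}b_1,\dots,\theta^{E_k(M)}b_k)\to w^\sharp(a_{v,i})\quad\text{as }M\to\infty.
\end{equation}
Laws of $\Gamma$ hold in $\overline\Gamma$, so this proves (a).

For (b) we have $k=d+1\ge3$. The closure $\overline\NN$ of $\NN(S)$ is invariant under Nielsen moves, and $w$ vanishes on it. It contains $(\theta,\id,\dots,\id,g)$ for every $g\in\overline\Gamma$. Fix $M\ge1$ and elements $b_i\in B$, $i\ne2$. Put $T=\theta^M$ and
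$$g=\prod_{i\ne2}T^{in}b_iT^{-in}.$$
Then $(\theta,T,g,\id,\dots,\id)\in\overline\NN$. For $i\ne2,3$, multiply the $i$-th entry on the right by $T^{-in}gT^{in}$; then replace the third entry by $T^{-3n}gT^{3n}$. Letting $n\to\infty$ and using (\ref{decay}), we get $(\theta b_1,T,b_3,\dots,b_k)\in\overline\NN$.

Multiplying entries on the left by powers of $T$, we see that the tuple in (\ref{limit}) lies in $\overline\NN$ whenever $b_2=\id$. Taking all $a_{v,2}=\id$ proves (b).
\end{proof}

In the second case we use a trajectory with as many distinct points as possible. This idea comes from Ab\'ert [Ab].

\begin{prop}\label{dil}
Let $\Gamma=\langle S\rangle\le\PP(I)$ be irreducible, and let $\NN(S)$ have an identity. Assume that $\tau_0$ and $\tau_1$ are not both positive on any element. Then $\Gamma'$ is abelian, and no word in $\F'\setminus\F''$ is a law of $\Gamma$.
\end{prop}

\begin{proof}
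The assumption means that $\tau_0$ is a negative multiple of $\tau_1$. Choose $t$ with $\tau_1(t)>0$, such that $\tau_1(t)$ generates $\tau_1(\Gamma)$ if this group is cyclic. Then $t$ pushes points near either endpoint towards that endpoint. So it has fixed points in $(0,1)$; let $[p',p]$ be their convex hull.

For $a\in\Gamma'$, Lemma \ref{kopell} shows that $a_n=t^{-n}at^n\to\id$ on compact intervals of $(0,1)\setminus[p',p]$. It also shows that $a_n$ is $e^{V(t)+1}$-bi-Lipschitz on such an interval for large $n$. Let $\Lambda$ be the closure in $(0,1)$ of the orbit $\Gamma p$.

\medskip

{\em Step 1. An identity with one free variable.}

Let $w$ be an identity of $\NN(S)$, and let $r>|w|$. In the free group on $T,X$, put
$$u=w\big(T,\ X,\ T^rXT^r,\ T^{2r}XT^{2r},\ \dots,\ T^{(d-1)r}XT^{(d-1)r}\big).$$
Since $r>|w|$, no two letters $X^{\pm1}$ cancel, and hence $u\ne1$. If $(s_1,\dots,s_d)$ is any tuple Nielsen equivalent to $S$, and $g\in\Gamma$, then
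$$\big(s_1,\ g,\ s_2s_1^rgs_1^r,\ \dots,\ s_ds_1^{(d-1)r}gs_1^{(d-1)r}\big)\in\NN(S).$$
Call a pair $(g,y)\in\Gamma\times(p,1)$ {\em admissible} if $y$ remains in $(p,1)$ while we apply, one by one, the letters of the above unreduced expression for $u(t,g)$. This is an open condition, and every pair $(\id,y)$ satisfies it. Passing to the limit in Lemma \ref{euclid}, we get $u(t,g)(y)=y$ for all admissible pairs.

\medskip

{\em Step 2. A local relation.}

Among admissible pairs with $y\in\Lambda$, choose one for which the trajectory of $y$ under the reduced word $u(t,g)$ has the largest number of distinct points. Distinct points stay distinct under small perturbations. By maximality, equal points therefore stay equal, as long as $y$ is perturbed within $\Lambda$.

The trajectory is closed, so along some subword $R$ it runs through a simple closed loop. The word $R$ involves $X$, because $t$ has no periodic points in $(p,1)$. Passing to a cyclic permutation of $R^{\pm1}$, we may write $R=R'X$. If $z_0\in\Lambda$ is the initial point of the loop, then $R(t,gh)(z)=z$ for all $h\in\Gamma$ near $\id$ and all $z\in\Lambda$ near $z_0$. Equivalently,
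\begin{equation}\label{local}
h(z)=g^{-1}R'(t,gh)^{-1}(z).
\end{equation}

Each letter $X^{\pm1}$ of $R$ corresponds to a passage between two points $z_i$ and $g(z_i)$, in one direction or the other. The points $z_0,\dots,z_q$ obtained in this way are distinct, since the loop is simple and $R$ is reduced. Take disjoint closed intervals $U_i\subset(0,1)$ centered at the $z_i$. Choose $\eta>0$ so small that $U=(z_0-\eta,z_0+\eta)\subset U_0$ and the following holds. If $\|h-\id\|<\eta$ and $z\in\Lambda\cap U$, then (\ref{local}) is valid, and its right side involves $h$ only on $U_1,\dots,U_q$. As $t^{\pm1}$ and $g^{\pm1}$ are Lipschitz, we obtain:

\medskip

$(*)$ {\em For every $K$ there is $C$ such that, if $h\in\Gamma$ satisfies $\|h-\id\|<\eta$ and is $K$-bi-Lipschitz on each of $U_1,\dots,U_q$, then $h$ is $C$-Lipschitz on $\Lambda\cap U$.}

\medskip

{\em Step 3. There are a neighborhood $W$ of $p$ and a constant $C'$ such that, for every $a\in\Gamma'$, the map $a_n$ is $C'$-Lipschitz on $\Lambda\cap W$ for all large $n$.}

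Choose $\gamma_1,\gamma_2\in\Gamma$ with $\gamma_1(p')>p$ and $|\gamma_2(p)-z_0|<\eta/2$. The intervals $t^{-N}\gamma_1[p',p]$ shrink to $p$. So for large $N$, the element $\sigma=\gamma_2t^{-N}\gamma_1$ maps $[p',p]$ into $(z_0-\eta/2,z_0+\eta/2)$. Fix such a $\sigma$.

The maps $\sigma a_n\sigma^{-1}$ tend to $\id$ outside $\sigma[p',p]$. By monotonicity, they are eventually within distance $\eta$ of $\id$. They are also eventually $K$-bi-Lipschitz on $U_1,\dots,U_q$, where $K$ depends only on $\sigma$ and $t$. Apply $(*)$ and take $W=\sigma^{-1}(U)$.

\medskip

{\em Step 4. If $a\in\Gamma'$ moves a point $y\in\Lambda$, then $a$ has no fixed point in $(0,1)$.}

Otherwise, after inverting $a$ if necessary, the points $y_j=a^{-j}(y)$ converge to a fixed point $z\in\Lambda$ of $a$. Conjugating, we may assume that $y,z\in(p,1)$. Fix $j$ and apply Step 3 to $a^j$. For large $n$, the points $t^{-n}y_j$ and $t^{-n}z$ lie in $\Lambda\cap W$, so
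$$|t^{-n}y-t^{-n}z|\le C'\,|t^{-n}y_j-t^{-n}z|.$$
By (\ref{dist}), the distortion of $t^{-n}$ between $y$ and $z$ is bounded independently of $n$. Hence $|y-z|\le C''|y_j-z|$ with $C''$ independent of $j$. This is absurd for large $j$.

\medskip

{\em Step 5.} If $\gamma(p)<p$, then $a=\gamma t\gamma^{-1}t^{-1}\in\Gamma'$ moves $p$. By Step 4, $a$ and its conjugates $a_n$ have no fixed points in $(0,1)$. If $\Lambda\ne(0,1)$, then $\Lambda$ has a gap $(y,z)$ with $p<y<z<1$. Since $a_n$ preserves $\Lambda$, either $a_n(y)\ge z$ or $a_n(z)\le y$. This contradicts $a_n\to\id$ on $(p,1)$. So $\Lambda=(0,1)$, and by Step 4 the group $\Gamma'$ acts freely on $(0,1)$.

By H\"older's theorem (see [Na2]), $\Gamma'$ with the pointwise order is isomorphic to an ordered subgroup of $\R$. The map $b\mapsto t^{-1}bt$ is an order-preserving automorphism of this subgroup, hence multiplication by some $\lambda>0$. We have $\lambda\ne1$, because $a_n\to\id$ on $(p,1)$.

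Finally, let $w\in\F_k'\setminus\F_k''$ be any word. For some $i$, the exponent sums $c_v$ of the letters $x_{v,i}$ in $w^\sharp$ are not all zero. In (\ref{edge}) take $\theta=t$, $E=E(M)$, $b_i=a$, and the other $b_j$ trivial. The value of $w$, viewed in $\R$, is $\sum_vc_v\lambda^{\langle v,E(M)\rangle}a$. For large $M$ one term of this sum dominates, so $w$ is not a law.
\end{proof}

{\bf Proof of Theorem \ref{laws}.} We use induction on $r$. If $w\notin\F'$, then $\Gamma$ has finite exponent and is therefore trivial. This covers $r=0$, and lets us assume that $w\in\F'$.

We may assume that $\Gamma=\langle S\rangle$ is finitely generated. It embeds in the product of its restrictions to the closures of its orbitals, so we may also assume that it is irreducible. Since $\Gamma$ has a law, $\NN(S)$ has an identity. By Corollary \ref{unique}, one of Propositions \ref{trans} and \ref{dil} applies.

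In the first case $w^\sharp$ is a law of $\Gamma'$. Hence so is $w$, written in a free basis of $\F'$. As $w\notin(\F')^{(r)}$, induction gives $(\Gamma')^{(r-1)}=1$. In the second case $w\in\F''$, so $r\ge2$, and $\Gamma''=1$.

The remaining assertions follow, since $\bigcap_r\F^{(r)}=1$. $\square$

\medskip

{\bf Proof of Theorem \ref{main}.} Let $S$ generate $\Gamma$, and suppose that the girth is bounded on $\NN(S)$. Lemma \ref{ident} provides an identity $w$. Choose $r\ge1$ such that $w^\flat$ does not lie in the $(r+1)$-st derived subgroup of the free group on its letters.

Let $G$ be the restriction of $\Gamma$ to the closure of an orbital. Then $w$ is also an identity for the restriction of $S$. By Corollary \ref{unique} and Propositions \ref{trans} and \ref{dil}, either $G'$ satisfies the law $w^\flat$, or $G'$ is abelian. By Theorem \ref{laws}, $G^{(r+1)}=1$ in both cases. Since $r$ does not depend on the orbital, $\Gamma^{(r+1)}=1$.

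This proves the second assertion. For the first, apply it to a generating $(k-1)$-tuple. $\square$

\medskip

The proof can be summarized as follows. Near an endpoint, the generators look like translations. If their relative speeds keep oscillating, ping-pong applies. Otherwise one element $t$ dominates, and conjugation by its powers makes commutators almost invisible. If $t$ can be chosen to move all points in one direction, distant copies of $\Gamma'$ act almost independently, as in $\Gamma'\wr\Z$; an identity of $\Gamma$ then yields a law of $\Gamma'$. If $t$ behaves like a dilation, we can concentrate the distortion of a commutator near a single point of a trajectory. An identity then bounds this distortion uniformly, which forces $\Gamma'$ to act freely.

\bigskip

\section{Proof of Theorem \ref{counter}}

We use two classical facts: finitely generated groups of exponent $4$ are finite [Sa], and their derived lengths are unbounded [R]. De Cornulier and Mann [CM] packed such finite groups into a finitely generated residually finite group with a law. We pack them in a similar way, after making them orderable.

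\begin{lem}\label{cover}
Every finite solvable group $Q$ is the quotient of a finitely generated left-orderable group by an abelian normal subgroup.
\end{lem}

\begin{proof}
We use induction on $|Q|$, the trivial group being clear. Let $Q_1$ be a normal subgroup of prime index $p$, and write $Q_1=H/A$ as in the statement. The group $H^p\rtimes\Z$, where $\Z$ permutes the factors cyclically, is finitely generated. It is left-orderable, being an extension of left-orderable groups. It maps onto $Q_1\wr(\Z/p\Z)$ with abelian kernel $A^p\times p\Z$. By the Kaloujnine--Krasner theorem, $Q$ embeds in this finite wreath product. Take the preimage of $Q$.
\end{proof}

Thus for each $r\ge1$ there is a left-ordered, finitely generated, virtually abelian, solvable group $H_r$ of derived length at least $r$ which satisfies $[x^4,y^4]=1$. Fix generators $g_{r,1},\dots,g_{r,d_r}$ of $H_r$, with word length $|\cdot|$, and put $g_{r,n}=1$ for all other $n\in\Z$. Order the set
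$$X=\{(n,r,g):n\in\Z,\ r\ge1,\ g\in H_r\}$$
lexicographically. Let $\Gamma$ be generated by the order-preserving bijections
$$t(n,r,g)=(n+1,r,g),\qquad f(n,r,g)=(n,r,g_{r,n}g).$$

The normal closure $N$ of $f$ contains $\Gamma'$. It acts on each set $\{n\}\times\{r\}\times H_r$ by left translations, so it satisfies $[x^4,y^4]=1$. Hence $\Gamma$ satisfies the required law. Moreover, the action on $\{0\}\times\{r\}\times H_r$ maps $N$ onto $H_r$.

If $\Gamma$ were virtually solvable, then $N$ would have a normal subgroup of finite index $m$ and derived length $l$. Every $H_r$, being solvable, would then have derived length at most $l+m$. So $\Gamma$ is not virtually solvable.

\medskip

It remains to realize $\Gamma$ by diffeomorphisms. We follow the method of Pixton and Tsuboi, using Yoccoz's family of maps (see [Na2]). For $a,b>0$, define $\phi_{a,b}:[0,a]\to[0,b]$ by
$$b^{-1}\cot(\pi\phi_{a,b}(x)/b)=a^{-1}\cot(\pi x/a).$$
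Then $\phi_{b,c}\circ\phi_{a,b}=\phi_{a,c}$, and
$$\phi_{a,b}'(x)=\frac1{1+\kappa\sin^2(\pi x/a)},\qquad\kappa=\frac{a^2}{b^2}-1.$$
This derivative equals $1$ at both endpoints. If $|\kappa|\le\min\{1/2,\omega(a)\}$, then $|\phi_{a,b}''|\le4\pi\omega(a)/a$. By concavity of $\omega$, this gives
\begin{equation}\label{mod}
|\phi_{a,b}'(x)-\phi_{a,b}'(y)|\le4\pi\,\omega(|x-y|).
\end{equation}

The group $H_r$ has polynomial growth. So we can choose $q_r\ge1$ and then $c_r>0$ with
$$c_r\sum_{n\in\Z,\ g\in H_r}(1+|n|+|g|)^{-q_r}\le2^{-r}.$$
Give the point $\xi=(n,r,g)$ the length
$$\ell(\xi)=c_rM^{-q_r},\qquad M=C_r+|n|+|g|,$$
where $C_r\ge1$ is still to be chosen. A generator $h\in\{t,f\}$ changes $M$ by at most $1$. By the hypothesis on $\omega$ with $\alpha=1/(2q_r)$, we have $\omega(\ell(\xi))\ge c_r^{\alpha}M^{-1/2}$ once $M$ is large. Hence we can take $C_r$ so large that, for all $n$ and $g$,
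\begin{equation}\label{ratio}
\left|\frac{\ell(\xi)^2}{\ell(h\xi)^2}-1\right|\le\frac{3q_r}{M}\le\min\{1/2,\ \omega(\ell(\xi))\}.
\end{equation}

Let $L=\sum_\xi\ell(\xi)$. Let $I_\xi\subset[0,L]$ be the interval of length $\ell(\xi)$ with left endpoint $\sum_{\xi'<\xi}\ell(\xi')$. These intervals have disjoint interiors, and their union has full measure. Let each $h\in\Gamma$ map $I_\xi$ onto $I_{h\xi}$ by the translate of $\phi_{\ell(\xi),\ell(h\xi)}$. This extends to a faithful action of $\Gamma$ on $[0,L]$ by homeomorphisms, in which $t$ has no interior fixed point.

For $h\in\{t,f\}$, let $D$ be the derivative of $h$ on the intervals $I_\xi$, and put $D=1$ elsewhere. Since the images of the $I_\xi$ also have full measure, $h(x)=\int_0^xD$. By (\ref{mod}) and (\ref{ratio}), and because $D=1$ at all endpoints of the $I_\xi$,
$$|D(x)-D(y)|\le8\pi\,\omega(|x-y|)\qquad(x,y\in[0,L]).$$
Also $D\ge2/3$. After rescaling $[0,L]$ to $I$, both generators therefore lie in $\Diff^{1,\omega}(I)$. Finally, $\Gamma$ is non-cyclic and has a law, so its girth is finite. $\square$

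\begin{rem}
In this construction, the part of the action coming from $H_r$ has H\"older derivative with exponent $1/q_r$, but these exponents tend to $0$. On the positive side, bounded variation enters through (\ref{dist}), and Kopell's lemma is false in class $C^{1+\alpha}$ for $\alpha<1$ (see [Na2]). So neither of our arguments applies to Question 1. A positive answer to it would show that the range of moduli in Theorem \ref{counter} cannot be extended to any H\"older modulus.
\end{rem}

\vspace{1cm}

{\bf R e f e r e n c e s}

\bigskip

[Ab] Ab\'ert, M. \ {\em Group laws and free subgroups in topological groups.} \ Bull. London Math. Soc. {\bf 37} (2005), 525--534.

\medskip

[Ak1] Akhmedov, A. \ {\em On the girth of finitely generated groups.} \ J. Algebra {\bf 268} (2003), 198--208.

\medskip

[Ak2] Akhmedov, A. \ {\em The girth of groups satisfying Tits Alternative.} \ J. Algebra {\bf 287} (2005), 275--282.

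\medskip

[Ak3] Akhmedov, A. \ {\em Girth Alternative for subgroups of $PL_o(I)$.} \ arXiv:1105.4908.

\medskip

[Ak4] Akhmedov, A. \ {\em On groups of diffeomorphisms of the interval with finitely many fixed points.} \ arXiv:1503.03852.

\medskip

[Ak5] Akhmedov, A. \ {\em On the height of subgroups of $\Homeo(I)$.} \ J. Group Theory {\bf 18} (2015), 93--108.

\medskip

[AM] Akhmedov, A., Mishra, P. \ {\em Girth Alternative for HNN extensions.} \ arXiv:2211.13326.

\medskip

[BE] Bartholdi, L., Erschler, A. \ {\em Ordering the space of finitely generated groups.} \ arXiv:1301.4669.

\medskip

[Br] Brin, M. \ {\em The free group of rank 2 is a limit of Thompson's group $F$.} \ Groups Geom. Dyn. {\bf 4} (2010), 433--454.

\medskip

[CM] de Cornulier, Y., Mann, A. \ {\em Some residually finite groups satisfying laws.} \ In: Geometric Group Theory, Birkh\"auser, 2007, 45--50.

\medskip

[K] Kopell, N. \ {\em Commuting diffeomorphisms.} \ Proc. Sympos. Pure Math. {\bf 14} (1970), 165--184.

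\medskip

[Mo] Monod, N. \ {\em Groups of piecewise projective homeomorphisms.} \ Proc. Natl. Acad. Sci. USA {\bf 110} (2013), 4524--4527.

\medskip

[N] Nakamura, K. \ {\em The girth alternative for mapping class groups.} \ Groups Geom. Dyn. {\bf 8} (2014); arXiv:1105.5422.

\medskip

[Na1] Navas, A. \ {\em Groups, orders, and laws.} \ Groups Geom. Dyn. {\bf 8} (2014), 863--882.

\medskip

[Na2] Navas, A. \ {\em Groups of Circle Diffeomorphisms.} \ Chicago Lectures in Mathematics, 2011.

\medskip

[PT] Plante, J., Thurston, W. \ {\em Polynomial growth in holonomy groups of foliations.} \ Comment. Math. Helv. {\bf 51} (1976), 567--584.

\medskip

[R] Razmyslov, Yu. P. \ {\em On a problem of Hall and Higman.} \ Izv. Akad. Nauk SSSR Ser. Mat. {\bf 42} (1978), 833--847.

\medskip

[S] Schleimer, S. \ {\em On the girth of groups.} \ Preprint.

\medskip

[Sa] Sanov, I. N. \ {\em Solution of Burnside's problem for exponent 4.} \ Leningrad State Univ. Ann. Math. Ser. {\bf 10} (1940), 166--170.

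\medskip

[T] Thurston, W. \ {\em A generalization of the Reeb stability theorem.} \ Topology {\bf 13} (1974), 347--352.

\medskip

[Y] Yamagata, S. \ {\em The girth of convergence groups and mapping class groups.} \ Osaka J. Math. {\bf 48} (2011), 233--249.

\end{document}
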